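\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Herm}{\mathrm{Herm}}
\newcommand{\Den}{\mathrm{Den}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
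\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Periods on unitary groups and central values of exterior square $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a criterion of Gan--Gross--Prasad type for the twisted exterior square $L$-function of a unitary group in $2n$ variables. Its central value is non-zero exactly when a Siegel Fourier coefficient of some cusp form in the packet pairs non-trivially with a theta series on $\U(n)$. The result holds in every rank, for tempered packets which are supercuspidal at one split place and discrete at the non-split real places, with arbitrary ramification. The proof rests on a Jacquet--Rallis fundamental lemma for Hermitian Siegel series.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Unitary forms of the exterior square integrals}

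Let $E/F$ be a quadratic extension of number fields, with quadratic character $\eta$. Fix a non-trivial character $\psi$ of $F\backslash\A$, a character $\mu$ of $E^\times\backslash\A_E^\times$ extending $\eta$, and $\tau\in E^\times$ with $\bar\tau=-\tau$. For every Hermitian space $V$ these data determine a Weil representation $\omega_V$ of $\U(V)(\A)$, with theta series $\theta(h,\phi)$.

In the Rankin--Selberg integral for $\GL_n\times\GL_n$, replace $\GL_n$ by $\U(V)$ and the mirabolic Eisenstein series by $\theta$. The result is the Fourier--Jacobi period of \cite{GGP12}. It does not unfold, but it still detects the central Rankin--Selberg value. This is the theorem of Boisseau, Lu and Xue \cite{BLX}, whose extension to all coranks uses the unramified computations of \cite{Boi}.

The mirabolic Eisenstein series also occurs in the integrals of Jacquet--Shalika \cite{JS} and Bump--Friedberg \cite{BF} for the exterior square. Relative Langlands duality treats all three integrals on the same footing \cite{BZSV,MWZ}. This suggests that the same substitution should give periods which detect central exterior square values. We show that it does.

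Let $G=G_n=\U(n,n)$ be the unitary group of $w_n=\smat{0}{1_n}{-1_n}{0}$. Put $m(g)=\mathrm{diag}(g,g^{*,-1})$ for $g\in\GL_n(E)$, where $g^*={}^t\bar g$, and $n(z)=\smat{1}{z}{0}{1}$ for $z\in\Herm_n$. A non-degenerate $T\in\Herm_n(F)$ defines a Hermitian space, with group $\U(T)=\{h \mid h^*Th=T\}$ and Weil representation $\omega_T$. For a cusp form $\varphi$ on $G$ and $\phi\in\omega_T$, the \emph{Jacquet--Shalika period} is the absolutely convergent integral
\[
\cP_T(\varphi,\phi)=\int_{[\U(T)]}\int_{[\Herm_n]}\varphi(n(z)m(h))\,\psi(-\tr Tz)\,\theta(h,\phi)\,dz\,dh .
\]
For totally definite $T$ this is an average of Fourier coefficients over a genus, as in B\"ocherer's conjecture. Next let $V_1$ and $V_2$ be Hermitian spaces of dimension $n$. For a cusp form $\varphi$ on $\U(V_1\oplus V_2)$ and $\phi\in\omega_{V_1}$, the \emph{Bump--Friedberg period} is
\[
\cP_{V_1,V_2}(\varphi,\phi)=\int_{[\U(V_1)\times\U(V_2)]}\varphi(h_1,h_2)\,\theta(h_1,\phi)\,dh_1\,dh_2 .
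\]

\subsection{Non-vanishing of central values}

Let $\Pi$ be a cuspidal automorphic representation of $\GL_{2n}(\A_E)$. We assume that it is \emph{Hermitian}, which means that it is conjugate self-dual and that $L(s,\Pi,\mathrm{As}\otimes\eta)$ has a pole at $s=1$. We make three hypotheses.
\begin{itemize}
\item[(H1)] $\Pi$ is tempered at every place.
\item[(H2)] At each real place of $F$ which does not split, $\Pi$ is the base change of a discrete series.
\item[(H3)] $\Pi$ is supercuspidal above some finite split place $v_0$ of $F$.
\end{itemize}
If $E/F$ is a CM extension, every regular algebraic conjugate self-dual cuspidal $\Pi$ is Hermitian and satisfies (H1) and (H2) \cite{Car,Mok}. In that case (H3) is the only hypothesis. By (H1), it makes no difference below whether the $L$-functions are complete or partial. The next two theorems are proved in \S\ref{sec:proofs}.

\begin{theorem}\label{thm:JS}
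Assume \textup{(H1)--(H3)}. The following are equivalent.
\begin{enumerate}
\item $L(\frac12,\Pi,\wedge^2\otimes\mu)\neq0$.
\item There are a cuspidal automorphic representation $\sigma$ of $G(\A)$ with weak base change $\Pi$, and a non-degenerate $T\in\Herm_n(F)$, such that $\cP_T$ is non-zero on $\sigma\otimes\omega_T$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:BF}
Assume \textup{(H1)--(H3)}. The following are equivalent.
\begin{enumerate}
\item $L(\frac12,\Pi)\,L(\frac12,\Pi,\wedge^2\otimes\mu)\neq0$.
\item There are Hermitian spaces $V_1,V_2$ of dimension $n$, and a cuspidal automorphic representation $\pi$ of $\U(V_1\oplus V_2)(\A)$ with weak base change $\Pi$, such that $\cP_{V_1,V_2}$ is non-zero on $\pi\otimes\omega_{V_1}$.
\end{enumerate}
\end{theorem}

For $n=1$ the exterior square is a Hecke $L$-function, and for $n=2$ it is a standard $L$-function in six variables. There is no such description for $n\geq3$, and as far as we know neither implication of either theorem was known there. The closest result is due to Leslie, Xiao and Zhang \cite{LXZ}. They treat the $\U(n)\times\U(n)$-period with no theta series, for $E/F$ everywhere unramified and under further local conditions. That period is related to the pole of the exterior square at $s=1$. We do not prove an Ichino--Ikeda refinement, and we do not identify the pair $(\sigma,T)$. We use the endoscopic classification for $\U(n,n)$ \cite{Mok}.

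\subsection{A fundamental lemma for Siegel series}

Now let $E/F$ be an unramified quadratic extension of $p$-adic fields, with $p$ odd. Let $\Den(X,T)$ be the normalized Siegel series of $T\in\Herm_n(F)$, recalled in \S\ref{subsec:siegel}. For $Y\in M_n(\oo_F)$ put
\begin{equation}\label{eq:Denprime}
\Den'(X,Y)=\sum_{Y\oo_F^n\subset M\subset\oo_F^n}(-X)^{\ell(\oo_F^n/M)},
\end{equation}
where $M$ runs over lattices and $\ell$ is the length. Extend $\Den'$ by zero to $M_n(F)$.

\begin{theorem}\label{thm:siegel}
The functions $\Den(X,\cdot)\otimes1_{\oo_E^n}$ on $\Herm_n(F)\times E^n$ and $\Den'(X,\cdot)\otimes1_{\oo_F^n\times\oo_F^n}$ on $M_n(F)\times F^n\times F^n$ are Jacquet--Rallis transfers of each other.
\end{theorem}

For $X=0$ this is the Jacquet--Rallis fundamental lemma \cite{Yun,BP21a}, and for $X=1$ it follows from a theorem of Leslie \cite{Les}. Our proof, in \S\ref{subsec:siegel}, extends the induction of Beuzart-Plessis \cite{BP21a}. Fourier transforms are used in a related way for the Jacquet--Ye transfer in \cite{MW}.

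To prove Theorem~\ref{thm:JS} we compare two relative trace formulae depending on a parameter $s$. On the unitary side we take the period $\cP_T$ in both variables of the doubling Eisenstein series. On the linear side we pair the Bump--Friedberg integral with the Flicker--Rallis period. Both spectral sides contain the factor $L(s+\frac12,\Pi)$, which is non-zero for $\Re(s)$ large. This isolates the exterior square, and it is why we need Theorem~\ref{thm:siegel} for general $X=q^{-2s}$.

The orbits which occur are those of Wang's trace formula \cite{Wan,LWZ} for the twisted Gan--Gross--Prasad conjecture. We regard orbital integrals as vectors in a principal series of $\U(1,1)$, so that no representatives have to be chosen. At the ramified places we use only test functions with regular support. This is enough because the local relative characters are locally integrable, an idea which we take from Ichino and Zhang \cite[Appendix~A]{Zha}.

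\subsection{Organization of the paper}

Orbital integrals and the geometric expansions are the subject of \S\ref{sec:orb}, and \S\ref{sec:FL} contains the fundamental lemmas. In \S\ref{sec:RTF} we compare the two trace formulae and obtain an identity of global relative characters. In \S\ref{sec:local} we show that local relative characters do not vanish on the regular set. The main theorems are deduced in \S\ref{sec:proofs}.

\section{Orbital integrals}\label{sec:orb}

\subsection{General notations}

\subsubsection{}
The field $F$ is either our number field or one of its completions. In the second case $E$ is the corresponding quadratic \'etale algebra. At Archimedean places, representations are smooth Fr\'echet, maps are continuous and tensor products are completed. We write $[\sG]=\sG(F)\backslash\sG(\A)$, and $Z_+\simeq\mathbb R_{>0}$ for the usual subgroup of the adelic centre of a general linear group.

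Put $|x|_E=|x\bar x|_F$ and $\chi=\mu|\cdot|_E^{1/2}$. The group $\GL_n(E)$ acts on Schwartz functions of a row vector by
\[
\rho(h)\Phi(x)=\chi(\det h)\Phi(xh),\qquad \Phi\in\cS(E^n).
\]
The representation $\omega_V$ is attached to $\mu$, $\psi$ and the skew-Hermitian form $\tau(\cdot,\cdot)$, with the conventions of \cite{GGP12,Boi}. Suppose that $E=F\times F$ and $\mu=(\mu_1,\mu_1^{-1})$. We then identify unitary groups with general linear groups by the first projection, so that $\omega_V(h)\phi(x)=\mu_1(\det h)|\det h|^{1/2}\phi(xh)$. Thus $\omega_V\boxtimes\bar\omega_V=\rho$ as representations of $\U(V)^2=\GL_n(E)$.

\subsubsection{}
A place is \emph{unramified} if it is finite and odd, $E/F$, $\mu$ and $\psi$ are unramified there, and $\tau$ is a unit. At such a place $q$ is the cardinality of the residue field of $F$, $V^\circ$ is $E^n$ with the identity form, and $\Lambda=\oo_E^n$. Put $\Phi^\circ=1_{\oo_E^n}$, and let $\phi^\circ\in\omega_{V^\circ}$ be the unit vector attached to $\Lambda$. For a matrix $Z$ put $\nu(Z)=\ell((\Lambda+Z\Lambda)/\Lambda)$. If the place is inert, then
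\begin{equation}\label{eq:gauss}
\langle\omega(h)\phi^\circ,\phi^\circ\rangle=(-q)^{-\nu(h)},\qquad \int_\Lambda\psi(v^*Zv)\,dv=(-q)^{-\nu(Z)}
\end{equation}
for $h\in\U(V^\circ)$ and $Z\in\Herm_n(F)$. Both formulae reduce at once to diagonal matrices.

Vector spaces carry self-dual measures. On reductive groups we fix local Haar measures, one for each isometry class in the unitary case. They are compatible with the identifications at split places, and give volume $1$ to hyperspecial subgroups at unramified places. Adelic groups carry the product measures. Measures on stabilizers are specified separately.

\subsection{The principal series of $\U(1,1)$}\label{subsec:rankone}

\subsubsection{}
Let $L$ be an \'etale $F$-algebra with a chosen basis. Put $L_E=L\otimes E$ and let $L_E^1$ be the kernel of the norm to $L$. The basis gives a gauge form on $L_E^1$, whose Lie algebra is $\tau L$, and hence a local measure $dt$. Put $\chi_L=\chi\circ N_{L_E/E}$ and $\eta_L=\eta\circ N_{L/F}$. For $\delta\in L^\times/N(L_E^\times)$, let $V_\delta$ be $L_E$ with the form $\tr_{L_E/E}(\delta x\bar y)$. The restriction $\omega_\delta$ of $\omega_{V_\delta}$ to $L_E^1$ is the Weil representation of $\U(1)$ over $L$ for the character $\mu\circ N_{L_E/E}$.

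Let $F$ be local, and write $L=\prod L_i$ as a product of fields. Let $\cI_L$ be the space of smooth functions $\cF$ on $\prod(L_{i,E}\setminus\{0\})$ such that $\cF(lk)=\chi_L(l)^{-1}\cF(k)$ for $l\in L^\times$. It is a model of the principal series of $\U(1,1)$ over $L$ induced from $\mu\circ N_{L_E/E}$, because each isotropic line of the doubled line is spanned by a vector $(\bar k,k)$. We identify $\cF$ with its restriction to $\U(1)\times\{1\}$, which is the function
\[
k/\bar k\longmapsto\chi_L(k)\cF(k)
\]
on $L_E^1$. There are two maps to $\cI_L$. The \emph{Godement section} of $\Phi\in\cS(L_E)$ is $k\mapsto\int_{L^\times}\Phi(lk)\chi_L(l)\,dl$. The \emph{Siegel--Weil section} of $\phi\otimes\bar\phi'\in\omega_\delta\otimes\bar\omega_\delta$ is $t\mapsto\langle\omega_\delta(t)\phi,\phi'\rangle$. Let $\cR_\delta$ be the image of the second map.

If $L_E$ is a field, each character of $L_E^1$ occurs exactly once in the sum of the two $\omega_\delta$ \cite{HKS}. If $L_E=L\times L$, then $\omega_\delta\otimes\bar\omega_\delta=\cS(L_E)$ and the two maps agree. Taking tensor products gives three facts for any $L$.
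\begin{itemize}
\item $\cI_L=\bigoplus_\delta\cR_\delta$, and the summands are irreducible and inequivalent.
\item The maps $\cS(L_E)\to\cI_L$ and $\bigoplus_\delta\omega_\delta\otimes\bar\omega_\delta\to\cI_L$ have continuous right inverses.
\item For $\delta\neq\delta'$, there is no non-zero $L_E^1$-invariant linear form on $\omega_\delta\otimes\bar\omega_{\delta'}$.
\end{itemize}

Let $F$ be $p$-adic. A vector of $\cS(L_E)=\bigotimes\cS(L_{i,E})$ is \emph{good} if it lies in the tensor product of the subspaces defined by $\Phi(0)=\hat\Phi(0)=0$. A vector of $\omega_\delta\otimes\bar\omega_{\delta'}$ is good if it satisfies this condition in the factors for which $L_{i,E}$ is split.

\subsubsection{}
Let $F$ be global. Let $\cI_L$ be the restricted tensor product of the local spaces with respect to the spherical vectors $\cF_v^\circ$ such that $\cF_v^\circ(1)=L(1,\eta_{L,v})$. Suppose first that $L$ is a field, and write $\cF=\cF_S\otimes\cF^{\circ,S}$ with $S$ large. Let $\mathrm{Eis}(g,z)$ be the Eisenstein series of a holomorphic section through $\cF_S$, completed outside $S$ by the spherical section with value $1$. Put
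\[
\cE_L(\cF)=L^S(1+2z,\eta_L)\,\mathrm{Eis}(1,z)\big|_{z=0}.
\]
If $\eta_L=1$, all these Eisenstein series vanish at $z=0$. So in every case $\cE_L(\cF)$ is finite and depends only on $\cF$. For general $L$ we take the tensor product of the forms $\cE_{L_i}$.

\begin{lem}\label{lem:SW}
\begin{enumerate}
\item Let $\Phi\in\cS(L_E\otimes\A)$ be good at one place, with Godement section $\cF$. Then $\int_{[L^\times]}\sum_{k\in L_E}\Phi(lk)\chi_L(l)\,dl=\cE_L(\cF)$.
\item Let $\delta\in L^\times$. Let $\Psi\in\omega_\delta\otimes\bar\omega_\delta$ be good at one place and standard outside a large set $S$, with Siegel--Weil section $\cF_S$ at $S$. Then
\[
\int_{[L_E^1]}(\theta\otimes\bar\theta)(t,t;\Psi)\,dt=\cE_L(\cF_S\otimes\cF^{\circ,S}),
\]
where the measure is $dt_v$ for $v\in S$ and gives volume $1$ to the maximal compact subgroup for $v\notin S$.
\item $\cE_L$ vanishes on $\bigotimes_v\cR_{\delta_v}$ unless $(\delta_v)$ comes from $L^\times$.
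\item Suppose that $L_E$ is a field. Let $\Sigma$ be a finite set of finite places and $\cF_\Sigma\neq0$. Then $\cE_L(\cF_\Sigma\otimes\cF^\Sigma)\neq0$ for some $\cF^\Sigma$.
\end{enumerate}
In \textup{(1)} and \textup{(2)} the integrands are rapidly decreasing.
\end{lem}

\begin{proof}
We may assume that $L$ is a field. The rapid decrease follows from Poisson summation. For (1), insert $|l|^{2z}$ and unfold for $\Re(z)$ large. If $L_E$ is split, (2) is the same as (1). Otherwise $[L_E^1]$ has volume $2L^S(1,\eta_L)$, and by the Siegel--Weil formula \cite{Ich} the value $\mathrm{Eis}(1,0)$ is twice the mean of the theta series. This gives (2). Assertion (3) is the vanishing of incoherent Eisenstein series at the centre \cite{Liu}.

Theta integrals are not identically zero. So by (2) and (3), an Eisenstein series is non-zero as soon as its section has a non-zero component in $\bigotimes_v\cR_\delta$ for some global $\delta$. In (4) this can be arranged by the choice of $\cF^\Sigma$. By weak approximation the Eisenstein series is then non-zero at a point whose components in $\Sigma$ are trivial, and we translate $\cF^\Sigma$ by this point.
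\end{proof}

\subsection{Matching}

\subsubsection{}
A monic polynomial $P$ of degree $n$ over $F$ is \emph{regular} if it is separable and $P(0)P(1)\neq0$. We then let $L=F[a]$ be the algebra generated by a root, with basis $1,a,\dots,a^{n-1}$.

Let $h\in\GL_n(E)$ act on $j\in M_n(E)$ by $h^{-1}j\bar h$. The \emph{invariant} of $j$ is the characteristic polynomial $P$ of $j\bar j$, and $j$ is regular if $P$ is. In that case the row vectors form a free $L_E$-module of rank one, with $a$ acting by $j\bar j$. The map $x\mapsto\overline{xj}$ is semilinear with square $a$. Hence a generator $x$ determines $b\in L_E$ with
\begin{equation}\label{eq:b}
\overline{xj}=\bar b\cdot x,\qquad b\bar b=a .
\end{equation}
Replacing $x$ by $k\cdot x$ replaces $b$ by $bk/\bar k$. By Hilbert 90 there is one orbit with invariant $P$ if $a$ is a norm from $L_E$, and none otherwise. Its stabilizer is $L^\times$.

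Let $V$ be Hermitian of dimension $n$, and let $(h_1,h_2)\in\U(V)^2$ act on $A\in\mathrm{End}(V)$ by $h_1^{-1}Ah_2$. The invariant of $A$ is the characteristic polynomial $P$ of $AA^\dagger$, where $A^\dagger$ is the adjoint. If $P$ is regular, the stabilizer is $L_E^1$, and it acts on $\omega_V\otimes\bar\omega_V$ by $\omega_\delta\otimes\bar\omega_{\delta a^{-1}}$ for some $\delta$. If $a=b\bar b$, the orbits with invariant $P$, for all $V$ together, are represented by $b\in\mathrm{End}(V_\delta)$ with $\delta\in L^\times/N(L_E^\times)$.

\subsubsection{}
Let $F$ be local. A \emph{linear test function} is a smooth map $f'$ from the set of regular $j$ to $\cS(E^n)$, with support bounded in $M_n(E)$. A \emph{unitary test function} is a family $f=(f^V)$ of smooth maps from the set of regular $A$ to $\omega_V\otimes\bar\omega_V$, with bounded supports, indexed by the isometry classes of $V$. The groups act by
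\[
(h\cdot f')(j)=\rho(h)f'(h^{-1}j\bar h),\qquad (h\cdot f^V)(A)=(\omega_V(h_1)\otimes\bar\omega_V(h_2))f^V(h_1^{-1}Ah_2).
\]
A test function is \emph{regular} if it has compact support in the regular set. It is \emph{good} if it is regular and its value at each point is good with respect to the stabilizer of that point.

Let $P$ be regular and $b\bar b=a$. Choose $(j,x)$ satisfying \eqref{eq:b}, and let $D(j,x)$ be the determinant of the rows $x,ax,\dots,a^{n-1}x$. Put $\tr(\phi\otimes\bar\phi')=\langle\phi,\phi'\rangle$, and define
\begin{align*}
O'(P,b;f')&=\chi(D(j,x))\int_{\GL_n(E)}(h\cdot f')(j)(x)\,dh,\\
O(P,b;f)&=\sum_\delta\int_{L_E^1\backslash\U(V_\delta)^2}\tr\,(h\cdot f^{V_\delta})(b)\,dh .
\end{align*}
The first expression does not depend on $(j,x)$. Regular orbits are closed, so both integrands have compact support modulo the stabilizer. The remaining integral over $L^\times$ in $O'$ is a convergent Tate integral. We say that $f'$ and $f$ \emph{match} if $O'(P,b;f')=O(P,b;f)$ for all $(P,b)$.

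\begin{lem}\label{lem:local}
\begin{enumerate}
\item The functions $O'_P:t\mapsto O'(P,bt;f')$ and $O_P:t\mapsto O(P,bt;f)$ belong to $\cI_L$.
\item Every regular test function, on either side, matches a regular one. For a given $(P,b)$, any element of $\cI_L$ is the section $O_P$ of a regular test function.
\item If $F$ is $p$-adic, every regular test function becomes good after adding finitely many functions $h\cdot g-g$ with $g$ regular.
\item If $E=F\times F$, identify $A$ with $j=(A_1,A_1^\dagger)$, where the index denotes the first projection. Then every test function matches a constant multiple of itself. The constant is non-zero, and equals $1$ at unramified places.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $D(j,kx)=N_{L_E/E}(k)D(j,x)$, so $O'_P$ is a Godement section. Replacing $b$ by $bt$ in $O$ amounts to inserting $\omega_\delta(t)\otimes1$ before taking the trace. So $O_P$ is a sum of Siegel--Weil sections.

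(2) By a partition of unity we may work near one polynomial. Then $L$ is fixed and $a$ runs over a small open set $\mathcal U\subset L^\times$. If $a$ is not a norm, there is no linear orbit and no condition to satisfy. Otherwise choose a smooth function $b(a)$ with norm $a$. The elements $j=b(a)$ and $A=b(a)$ form slices with constant stabilizers. Hence, as functions of $(a,t)$, the regular orbital integrals on the two sides are the images in $C_c^\infty(\mathcal U,\cI_L)$ of
\[
C_c^\infty(\mathcal U,\cS(L_E))\qquad\text{and}\qquad C_c^\infty\Big(\mathcal U,\bigoplus_\delta\omega_\delta\otimes\bar\omega_\delta\Big).
\]
Both images are the whole space by \S\ref{subsec:rankone}.

(3) Regular test functions are spanned by the functions $\int\alpha(h)\,h\cdot(1_{\mathcal U}\otimes\Psi)\,dh$. Here $1_{\mathcal U}\otimes\Psi$ is a measure on a slice with constant stabilizer, and $\alpha$ is smooth with compact support. Modulo the functions $h\cdot g-g$, such a function depends only on $\int\alpha$ and on the image of $\Psi$ in the coinvariants of the stabilizer. For each factor $L_i^\times$ of the stabilizer, with uniformizer $\varpi_i$ and residual cardinality $q_i$, consider the operator $(\varpi_i^2-q_i^2)(\varpi_i^2-q_i^{-2})$. Its image satisfies $\Phi(0)=\hat\Phi(0)=0$ in that factor, and it acts on coinvariants by a non-zero scalar. Apply these operators to $\Psi$ and rescale.

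(4) Write $b=(b_1,b_2)$ and take $A_1=b_1$, $j=(b_1,b_2)$ and $x=(x_1,x_1)$. Then $\tr\Phi=\int_{F^n}\Phi(y,y)\,dy$. Substitute $y=l\cdot x_1$. We have $dy=|\tau|_E^{n/2}\chi(D(j,x))\,|l|\,dt$, where $t=(l,l^{-1})$. Hence $O=|\tau|_E^{n/2}O'$.
\end{proof}

\subsection{Geometric expansions}

Let $F$ be global, and consider products $f'=\bigotimes f'_v$ and $f=\bigotimes f_v$ of local test functions. For almost all $v$ we require that they be supported on integral matrices and that $f_v^V=0$ for $V\neq V^\circ$. We also require that they take the values $\Phi^\circ$ and $\phi^\circ\otimes\bar\phi^\circ$ at the integral matrices for which $P(0)P(1)$ is a unit.

Let $\cE(\Phi)$ be the value at $z=0$ of the continuation of $\int_{Z_+}\sum_{x\in E^n\setminus0}\rho(r)\Phi(x)|\det r|_E^z\,dr$. Thus $\cE(\rho(h)\Phi)$ is the mirabolic Eisenstein series at its centre. Summing over rational regular elements, put
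\[
I(f')=\int_{Z_+\backslash[\GL_{n,E}]}\sum_j\cE\big((h\cdot f')(j)\big)\,dh,\qquad
J(f)=\sum_V\int_{[\U(V)]^2}\sum_A(\theta\otimes\bar\theta)\big(1,1;(h\cdot f^V)(A)\big)\,dh .
\]

\begin{prop}\label{prop:geom}
Suppose that $f'$ and $f$ are good at some finite place. Then $I(f')$ and $J(f)$ converge absolutely, and
\[
I(f')=\sum_P\cE_L\Big(\bigotimes_vO'_{P,v}\Big),\qquad J(f)=\sum_P\cE_L\Big(\bigotimes_vO_{P,v}\Big).
\]
These are finite sums over the regular $P$ for which $a$ is a norm, with one global $b$ chosen for each $P$. In particular $I(f')=J(f)$ if $f'$ and $f$ match everywhere.
\end{prop}

\begin{proof}
The supports are bounded, so finitely many $P$ contribute. Fix one of them. For almost all $v$ the algebra $\oo_{F_v}[a]$ is \'etale. At these places the integral points with invariant $P$ form a single orbit under the maximal compact subgroup, and both local sections equal $\cF_v^\circ$. Hence only finitely many rational orbits contribute.

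Unfold the contribution of one orbit. The outer integral, modulo the adelic stabilizer, has compact support. The inner integral is that of a theta series over $[L^\times]$ or $[L_E^1]$, and the integrand decreases rapidly by goodness. On the linear side we conclude by Lemma~\ref{lem:SW}(1).

On the unitary side, suppose that $a$ is not a norm. By the Hasse principle it is not a norm at some place $v$. There the inner integral is an invariant form on $\omega_\delta\otimes\bar\omega_{\delta a^{-1}}$, so it vanishes. If $a=b\bar b$, expand $\bigotimes O_{P,v}$ as a sum over families $(\delta_v)$. By Lemma~\ref{lem:SW}(3) only the families coming from a global class $\delta$ survive. That class is unique by the Hasse principle, and by Lemma~\ref{lem:SW}(2) its term is the contribution of $b\in\mathrm{End}(V_\delta)$.
\end{proof}

\section{Fundamental lemmas}\label{sec:FL}

In this section we work at an unramified inert place.

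\subsection{Proof of Theorem~\ref{thm:siegel}}\label{subsec:siegel}

\subsubsection{}
The group $\GL_n(F)$ acts on triples $(Z,u,u')$ consisting of a matrix, a column and a row. The group $\U(V^\circ)$ acts on pairs $(Z,u)\in\Herm_n(F)\times E^n$, for which we put $u'=u^*$. The invariants are the characteristic polynomial of $Z$ and the moments $\lambda_i=u'Z^iu$ for $0\leq i<n$. Linear orbital integrals are weighted by $\eta$ of the determinant of the rows $u'Z^i$. Two functions are \emph{Jacquet--Rallis transfers} if their regular semisimple orbital integrals are the same function of the invariants, the unitary one being extended by zero. This relation is preserved by the following operations.
\begin{itemize}
\item[(a)] The substitution $Z\mapsto Z+c\,uu'$ for $c\in F$, and the substitution $Z\mapsto1-Z$.
\item[(b)] The substitution $(u,u')\mapsto(cu,cu')$ for $c\in F^\times$, provided that the linear function is multiplied by $\eta(c)^n$.
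\item[(c)] The Fourier transform in $Z$, and the Fourier transform in $(u,u')$.
\end{itemize}
Here (a) and (b) are immediate. Assertion (c) is \cite[Theorem~4.17]{Zha}, whose constants equal $1$ here by the fundamental lemma. We also use the existence of transfers \cite[Theorem~2.6]{Zha}.

Put $t_n=(-q)^{-n}X$ and $t'_n=-q^{-n}X$. Define
\[
\mathsf s_n(Z)=\frac{t_n^{\nu(Z)}}{\prod_{i=1}^n(1-(-q)^{-i}X)}\ \text{ on }\Herm_n(F),\qquad
\mathsf s'_n(Z)=\frac{(t'_n)^{\nu(Z)}}{\prod_{i=1}^n(1+q^{-i}X)}\ \text{ on }M_n(F).
\]
These are power series in $X$ whose coefficients are Schwartz functions, and all statements below are meant coefficientwise. By definition $\Den(X,\cdot)$ is the Fourier transform of $\mathsf s_n$. It is supported on integral matrices, invariant under $\GL_n(\oo_E)$, polynomial in $X$ at non-degenerate matrices, and satisfies $\Den(X,T\oplus1)=\Den(X,T)$ (see \cite[\S3]{LZ}). On the linear side, the formula for the zeta function of $\oo_F^n$ gives
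\[
\mathsf s'_n=\sum_{M\supset\oo_F^n}(t'_n)^{\ell(M/\oo_F^n)}\,1_{\mathrm{Hom}(\oo_F^n,M)} .
\]
Its Fourier transform is therefore $\Den'(X,\cdot)$.

\subsubsection{}
We prove Theorem~\ref{thm:siegel} by induction on $n$, the case $n=0$ being empty. Assume it in rank $n$. For $z\in F$ put
\[
\gamma_z(Z,u)=\mathsf s_{n+1}\mat{Z}{u}{u^*}{z},\qquad \gamma'_z(Z,u,u')=\mathsf s'_{n+1}\mat{Z}{u}{u'}{z}.
\]
If $z\in\oo_F$, then $\gamma_z=\gamma_0$ and $\gamma'_z=\gamma'_0$. The integer $-\nu(Z)$ is the least valuation of a minor of $Z$, the empty minor included. Pivoting at the entry $z$ permutes the minors up to signs and a common factor $z^{-1}$. So for $\val z=-k<0$ we have
\begin{equation}\label{eq:pivot}
\gamma_z(Z,u)=t_{n+1}^k\,\gamma_0\Big(Z-\frac{uu^*}z,\frac uz\Big),\qquad
\gamma'_z(Z,u,u')=t_{n+1}^k\,\eta(z)^n\,\gamma'_0\Big(Z-\frac{uu'}z,\frac uz,\frac{u'}z\Big),
\end{equation}
where we used $t'_{n+1}=(-1)^nt_{n+1}$. It follows that
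\begin{equation}\label{eq:K}
\int_F\gamma_z\,\psi(-z)\,dz=(1+\mathcal K)\gamma_0,\qquad \int_F\gamma'_z\,\psi(-z)\,dz=(1+\mathcal K')\gamma'_0,
\end{equation}
where the operators $\mathcal K$ and $\mathcal K'$ are divisible by $X$. By (a) and (b), they take a pair of transfers to a pair of transfers.

The left-hand sides of \eqref{eq:K} are the inverse Fourier transforms of
\[
\Den\Big(X,\mat{T}{v}{v^*}{1}\Big)=\Den(X,T-vv^*)\,1_\Lambda(v)
\]
and of its analogue for $\Den'$. They are transfers by the induction hypothesis, (a) and (c). Inverting $1+\mathcal K$ and $1+\mathcal K'$ by geometric series shows that $\gamma_0$ and $\gamma'_0$ are transfers. By \eqref{eq:pivot}, so are $\gamma_z$ and $\gamma'_z$ for every $z$.

We finish as in \cite{BP21a,Les}. Let $\mathcal D$ be the difference of the orbital integrals, in rank $n+1$, of $\mathsf s_{n+1}$ and $\mathsf s'_{n+1}$ tensored with the characteristic functions of the integral vectors. Clearly $\mathcal D=0$ where $\lambda_0\notin\oo_F$. Suppose that $\lambda_0$ is a unit. On each side the maximal compact subgroup is then transitive on the integral vectors with this value of $\lambda_0$. So the two orbital integrals reduce to rank $n$ orbital integrals of $\gamma_z$ and $\gamma'_z$, with $z=\lambda_1/\lambda_0$, and $\mathcal D=0$ there too.

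By \cite{BP21a}, the group $\mathrm{SL}_2(F)$ acts on the space of orbital integrals. The element $\smat1c01$ acts by $\psi(c\lambda_0)$, and the Weyl element acts by the Fourier transform in the vector variable. We have shown that $\mathcal D$ is fixed by $\smat1c01$ for $\val c\geq-1$, and by (c) it is fixed by the Weyl element. These elements generate $\mathrm{SL}_2(F)$. Hence $\mathcal D$ is supported on $\lambda_0=0$, and so it vanishes. A Fourier transform in $Z$ gives the theorem in rank $n+1$. \qed

\subsection{The basic functions}

For a regular $j\in M_n(\oo_E)$, we write $\Den'(X,1-j\bar j)$ for the value of \eqref{eq:Denprime} at a matrix over $\oo_F$ with the same elementary divisors as $1-j\bar j$. Define
\[
f'_X(j)=1_{M_n(\oo_E)}(j)\Den'(X,1-j\bar j)\,\Phi^\circ,\qquad
f_X^{V^\circ}(A)=1_{M_n(\oo_E)}(A)\Den(X,1-AA^*)\,\phi^\circ\otimes\bar\phi^\circ,
\]
and $f_X^V=0$ for $V\neq V^\circ$.

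\begin{theorem}\label{thm:FL}
The functions $f'_X$ and $f_X$ match.
\end{theorem}

The proof is completed in \S\ref{subsec:descent}. Both orbital integrals vanish unless $P$ has integral coefficients.

\begin{lem}\label{lem:unit}
We have $O'(P,b;f'_X)=O(P,b;f_X)$ if $P$ is integral and $P(0)$ is a unit. In particular, taking $X=0$, the functions $1_{\GL_n(\oo_E)}\Phi^\circ$ and $1_{\GL_n(\oo_E)}\phi^\circ\otimes\bar\phi^\circ$ match.
\end{lem}

\begin{proof}
The ring $\oo_E[a]$ is \'etale over the complete semilocal ring $\oo_F[a]$. So $a=b_0\bar b_0$ for some $b_0\in\oo_E[a]^\times$. By continuity it is enough to treat $b=b_0t$, where $t=k/\bar k$ and $k=l+\tau$ with $l=\sum l_ia^i\in L$. If a matrix $a'$ has characteristic polynomial $P$, we write $b_0(a')$, $l(a')$ and $t(a')$ for the corresponding polynomials in $a'$. Let $\Orb(\lambda)$ be the Jacquet--Rallis orbital integral, at the invariants $(P,\lambda)$, of $\Den(X,1-\cdot)\otimes1_\Lambda$. By Theorem~\ref{thm:siegel} it is also that of the analogous linear function. We show that both sides equal
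\begin{equation}\label{eq:common}
\chi_L(k)\int_{F^n}\Orb(\lambda)\,\psi\Big(\sum_il_i\lambda_i\Big)\,d\lambda .
\end{equation}

On the unitary side put $a'=h_1^{-1}ah_1$. The matrix $h_1^{-1}b_0h_2=b_0(a')h_1^{-1}h_2$ is integral if and only if $a'$ and $h_1^{-1}h_2$ are integral. By \eqref{eq:gauss},
\[
O(P,b;f_X)=\sum_{\delta:\,V_\delta\simeq V^\circ}\int_{L_E^1\backslash\U(V^\circ)}\Den(X,1-a')\,(-q)^{-\nu(t(a'))}\,dh_1 .
\]
Since $2\tau$ is a unit, $\Lambda+l(a')\Lambda=(l(a')-\tau)(\Lambda+t(a')\Lambda)$. Using \eqref{eq:gauss} again,
\[
(-q)^{-\nu(t(a'))}=\chi_L(k)\int_\Lambda\psi(v^*l(a')v)\,dv .
\]
Up to a unit, $v\mapsto\lambda=(v^*a'^iv)_i$ is the moment map of $L_E^1$ in the basis $(\tau a^i)$. Hence $dv=dt\,d\lambda$, and we obtain \eqref{eq:common}.

On the linear side realize $a$ in $\GL_n(F)$. Take $j=b_0(a)$ and $x=k\cdot x_0$, where $x_0\in F^n$ is a cyclic row vector. Put $a'=h^{-1}ah$. The matrix $h^{-1}j\bar h=b_0(a')h^{-1}\bar h$ is integral if and only if $a'$ is integral and $h\in\GL_n(F)\GL_n(\oo_E)$. For $h\in\GL_n(F)$ put $u'=x_0h$, and let $D_0$ be the determinant of the rows $u'a'^i$. Then
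\[
O'(P,b;f'_X)=\chi_L(k)\int_{\GL_n(F)}\Den'(X,1-a')\,\Phi^\circ\big(u'l(a')+\tau u'\big)\,\eta(D_0)|D_0|_F\,dh .
\]
Now $\Phi^\circ(u'l(a')+\tau u')=1_{\oo_F^n}(u')\int_{\oo_F^n}\psi(u'l(a')u)\,du$. Moreover $d\lambda=|D_0|_F\,du$ for $\lambda_i=u'a'^iu$. We obtain \eqref{eq:common} again.
\end{proof}

\subsection{The spherical Hecke algebra}

For a spherical function $\alpha$ we write $\hat\alpha(\Pi')$ for its eigenvalue on an unramified representation $\Pi'$.

\begin{lem}\label{lem:sep}
Let $\mathsf m$ be a finite complex measure on the set of unitary cuspidal representations of $\GL_N(\A_E)$ unramified outside a finite set $S$. Suppose that $\int\hat\alpha\,d\mathsf m=0$ for every $\alpha$ in the spherical Hecke algebra of the split places outside $S$. Then $\mathsf m=0$.
\end{lem}

\begin{proof}
The set in question is a countable union of lines. The functions $\hat\alpha$ form a unital algebra of bounded continuous functions which is stable under conjugation. It separates points by Ramakrishnan's theorem \cite{Ram}. Apply the Stone--Weierstrass theorem.
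\end{proof}

\begin{prop}\label{prop:hecke}
Let $v$ be an unramified inert place and let $\alpha$ be in the spherical Hecke algebra of $\GL_n(E_v)$. Then $\alpha\,\Phi^\circ$ matches the function $\alpha\,\phi^\circ\otimes\bar\phi^\circ$ on $V^\circ$, extended by zero to the other space.
\end{prop}

\begin{proof}
The argument is global, in the manner of \cite{Clo,Les}.

\emph{Step 1: a cuspidal test function.} Fix an unramified split place $u$. Let $\vartheta$ be a cuspidal character of $\GL_n$ over the residue field, inflated to $\GL_n(\oo_{F_u})$ and extended by zero. At $u$ we use $(\vartheta\otimes\vartheta)\Phi^\circ$ and its match from Lemma~\ref{lem:local}(4). Suppose that $P(1+Y)$ is an Eisenstein polynomial. Take $j=(a,1)$ and $x=(x_1,x_1)$, and integrate first over the second copy of $\GL_n(F_u)$. This gives
\[
O'=\frac{\chi(D(j,x))}{\vartheta(1)}\int_{\GL_n(F_u)}\vartheta(h^{-1}ah)\,1_{\oo_F^n}(x_1h)\,|\det h|\,dh .
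\]
Every integral conjugate of $a$ has regular unipotent reduction, where $\vartheta$ equals $(-1)^{n-1}$. So $O'_{P,u}\neq0$.

\emph{Step 2: a global identity.} Consider global test functions which are as in Step 1 at $u$. At the other places of a finite set $S$ not containing $v$, take them regular and matching, and good at one finite place $v_1$. Outside $S$ take them to be given by a spherical function $\beta$ on $\GL_n(\A_E^S)$.

Then $I(f')$ is the integral of an automorphic kernel $K(h,\bar h)$ of $\GL_{n,E}$ against the mirabolic Eisenstein series. Likewise $J(f)$ is a finite sum of integrals of kernels $K(h_1,h_2)$ against $\theta\otimes\bar\theta$. These kernels are cuspidal because of the place $u$. Their spectral expansions give
\[
I(f')=\int\hat\beta\,d\mathsf m',\qquad J(f)=\int\hat\beta\,d\mathsf m,
\]
with finite measures $\mathsf m'$ and $\mathsf m$ that do not depend on $\beta$. Suppose that $\beta$ is the unit at all inert places. The test functions then match everywhere, by Lemma~\ref{lem:unit}, Lemma~\ref{lem:local}(4) and the invariance of spherical functions under transposition. Proposition~\ref{prop:geom} and Lemma~\ref{lem:sep} give $\mathsf m'=\mathsf m$. Hence $I(f')=J(f)$ for $\beta=\alpha$ as well.

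\emph{Step 3: isolating an orbit.} Let $\mathcal D_P=O'_{P,v}-O_{P,v}$ be the difference of the sections attached to $\alpha$. Orbital integrals are locally constant. By weak approximation for $j$, it is enough to prove that $\mathcal D_P=0$ when $P$ is the invariant of a global regular $j$ and $P(1+Y)$ is Eisenstein at $u$. Then $L_u$ is a field, and since $u$ splits, $L_E$ is a field.

By Lemma~\ref{lem:local}(2) and (3), we may prescribe the section at $P$ arbitrarily at every place of $S\setminus\{u\}$, and $S$ may be as large as we like. Multiply the test functions at $v_1$ by the characteristic function of a small neighbourhood of $P$. Then no other polynomial contributes in Proposition~\ref{prop:geom}. Step 2 gives $\cE_L(\mathcal D_P\otimes O'_{P,u}\otimes\cF^{u,v})=0$ for every $\cF^{u,v}$. By Step 1 and Lemma~\ref{lem:SW}(4), $\mathcal D_P=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:FL}}\label{subsec:descent}

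Let $P$ be integral. In terms of $\oo_E$-lattices in $L_E$, the definitions read
\begin{align*}
O'(P,b;f'_X)&=\sum_{M\ni1,\ \overline{bM}\subset M}(-q)^{-\ell(M/\oo_E[a])}\,\Den'(X,(1-a)|_M),\\
O(P,b;f_X)&=\sum_\delta\sum_{(M_1,M_2)}\frac{(-q)^{-\ell(M_1/M_1\cap M_2)}}{\mathrm{vol}(\mathrm{Stab}(M_1,M_2))}\,\Den(X,(1-a)|_{M_1}).
\end{align*}
In the second sum $(M_1,M_2)$ runs over the $L_E^1$-orbits of pairs of self-dual lattices in $V_\delta$ with $bM_2\subset M_1$. By duality $\bar bM_1\subset M_2$. So all the lattices that occur are $\oo_E[a]$-modules.

By Hensel's lemma $\oo_F[a]=\oo_F[a_0]\times\oo_F[a_1]$, with $a_0$ topologically nilpotent and $a_1$ a unit. The lattices, the weights and the measure on $L_E^1$ decompose accordingly. Since $1-a_0$ is a unit, the two Siegel series depend only on the second factor. Each orbital integral is therefore a product of two orbital integrals of smaller or equal rank. The factors at $a_1$ agree by Lemma~\ref{lem:unit}. The factors at $a_0$ agree by Proposition~\ref{prop:hecke}, applied to the characteristic function of the integral matrices whose determinant has a given valuation. \qed

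\section{Comparison of relative trace formulae}\label{sec:RTF}

Unless the contrary is stated, $s$ is a fixed complex number with large real part.

\subsection{The linear side}

\subsubsection{}
Let $G'=\GL_{2n,E}$, and let $H'=\GL_{n,E}\times\GL_{n,E}$ be its block diagonal subgroup. For a cusp form $\varphi$ on $Z_+\backslash[G']$ put
\[
Z(s,\varphi,\Phi)=\int_{Z_+\backslash[H']}\varphi(h)\,\cE(\rho(h_1)\Phi)\left|\frac{\det h_2}{\det h_1}\right|_E^sdh,\qquad
\beta(\varphi)=\int_{Z_+\backslash[\GL_{2n,F}]}\varphi(g)\eta(\det g)\,dg .
\]
The period $\beta$ is non-zero exactly on the Hermitian representations, and it factors into local forms $\beta_v$ \cite{Fli,Zha2}. We view these as generalized vectors.

To describe the local factors of $Z$, conjugate $H'$ so that $h_1$ occupies the even rows and columns. Let $N$ be the upper unipotent subgroup of $G'$ and $e=(0,\dots,0,1)$. For a Whittaker function $W$ put
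\[
Z_v(s,W,\Phi)=\int_{(N\cap H')\backslash H'}W(h)\,\rho(h_1)\Phi(e)\left|\frac{\det h_2}{\det h_1}\right|_E^sdh .
\]
Suppose that $\Pi_v$ is tempered. The usual bound on Whittaker functions reduces this to a Mellin integral in the coordinates $a_i/a_{i+1}$ of the torus, where $a_{2n+1}=1$. The exponent is $k/2$ for $i=2k$, and $k/2+s+\frac12$ for $i=2k+1$. So $Z_v$ converges and is holomorphic for $\Re(s)>-\frac12$. It is not identically zero at any such $s$: the Kirillov model contains all compactly supported functions \cite{Kem}, and we may take $\Phi$ concentrated near $e$.

For $\mathbf f\in C_c^\infty(G'(\A))$ put $I_\Pi(s,\mathbf f\otimes\Phi)=Z(s,\Pi(\mathbf f)\beta,\Phi)$, and define $I_{\Pi_v}$ in the same way. Let the data be factorizable and standard outside a large set $S$. The unfolding and unramified computation of Bump and Friedberg \cite{BF} (see \cite{LXZ,JLS} for twists) give
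\begin{equation}\label{eq:BF}
I_\Pi(s,\mathbf f\otimes\Phi)=c\,L^S(s+\tfrac12,\Pi)\,L^S(\tfrac12,\Pi,\wedge^2\otimes\mu)\prod_{v\in S}I_{\Pi_v}(s,\mathbf f_v\otimes\Phi_v),\qquad c\neq0 .
\end{equation}
This is obtained by continuation in the parameter of the Eisenstein series. The same argument shows that the exterior square $L$-function is holomorphic at $\frac12$.

\subsubsection{}
A local \emph{linear datum} is an element of $C_c^\infty(G')\otimes\cS(E^n)$. The map $g\mapsto g\bar g^{-1}$ identifies $G'/\GL_{2n,F}$ with the variety $c\bar c=1$. The points whose upper left block $j$ is regular are the matrices
\[
c(j,B)=\mat{j}{B}{\bar B^{-1}(1-\bar jj)}{-\bar B^{-1}\bar jB},\qquad B\in\GL_n(E).
\]
A linear datum is \emph{regular} if it is supported above this open set. Put
\[
\tilde{\mathbf f}(g\bar g^{-1})=\int_{\GL_{2n}(F)}\mathbf f(gx)\mu(\det gx)\,dx,
\]
and define a linear test function by
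\[
p'(\mathbf f\otimes\Phi)(j)=\int_{\GL_n(E)}\tilde{\mathbf f}(c(j,B))\,\mu^{-1}(\det B)|\det B|_E^s\,dB\cdot\Phi .
\]
Let $H'$ act on data by left translation, tensored with $\rho(h_1)|\det h_2/\det h_1|_E^s$. Then $I_\Pi$ is invariant and $p'(h\cdot D')=h_1\cdot p'(D')$. The map $p'$ sends regular data onto regular test functions.

\subsection{The unitary side}

\subsubsection{}
Let $\mathrm I(s)$ be the space of smooth functions $\xi$ on $G_{2n}$ such that $\xi(n(z)m(x)g)=|\det x|_E^{s+n}\xi(g)$. Let $\mathrm{Eis}(\cdot,\xi)$ be the Siegel Eisenstein series. Let $\iota:G\times G\to G_{2n}$ be the doubling embedding, so that
\[
\iota(m(h_1),m(h_2))=m(\mathrm{diag}(h_1,h_2)),\qquad \iota(n(z_1),n(z_2))=n(\mathrm{diag}(z_1,-z_2)).
\]
Put $\xi^\flat(g)=\xi(g_0\iota(1,g))$, where $g_0$ represents the open orbit and has diagonal stabilizer. The map $\xi\mapsto\xi^\flat$ is injective. It turns the action of $G\times G$ into left and right translation, and locally its image contains $C_c^\infty(G)$. We use three facts from the doubling method \cite{PSR,LR,Yam}.
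\begin{itemize}
\item The kernel $\mathrm{Eis}(\iota(g_1,g_2),\xi)$ acts on a cuspidal representation $\sigma$ by $\sigma(\xi^\flat)$.
\item At an unramified place let $\xi^\circ$ be the spherical section with $\xi^\circ(1)=\prod_{i=1}^{2n}L(2s+i,\eta^i)$. It acts on the spherical vector of $\sigma_v$ by $L(s+\frac12,\mathrm{BC}(\sigma_v))$.
\item For tempered $\sigma_v$, the map $\xi\mapsto\sigma_v(\xi^\flat)\in\sigma_v\otimes\bar\sigma_v$ is continuous, and holomorphic for $\Re(s)>-\frac12$.
\end{itemize}
With $\varphi$ running over an orthonormal basis of $\sigma$, put
\[
J^T_\sigma(\xi\otimes\phi\otimes\bar\phi')=\sum_\varphi\cP_T(\sigma(\xi^\flat)\varphi,\phi)\,\overline{\cP_T(\varphi,\phi')} .
\]

\subsubsection{}
A local \emph{unitary datum} is a family $D^T\in\mathrm I(s)\otimes\omega_T\otimes\bar\omega_T$ indexed by the isometry classes of $T$. Data for $T$ and $x^*Tx$ are identified by means of $\iota(m(x),m(x))$. Put
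\[
\bT(A)=\mat{T}{TA}{A^*T}{T},\qquad \Wh_\bT(\xi)=\int_{\Herm_{2n}(F)}\xi(w_{2n}n(z))\,\psi(-\tr\bT z)\,dz .
\]
The form $\bT(A)$ is equivalent to $T\oplus T(1-AA^\dagger)$, so it is non-degenerate when $A$ is regular. Define
\[
p(\xi\otimes\phi\otimes\bar\phi')(A)=|\det T|_F^{2(n-s)}\,\Wh_{\bT(A)}(\xi)\cdot\phi\otimes\bar\phi' .
\]
The first factor makes $p$ compatible with our identifications, and it disappears globally by the product formula. The map $p$ is $\U(T)^2$-equivariant and $J_\sigma^T$ is invariant.

For $\kappa\in C_c^\infty(\Herm_{2n}(F))$, write $\kappa(\bT)=\int\check\kappa(z)\psi(\tr\bT z)\,dz$ and put $\kappa\cdot\xi=\int\check\kappa(z)\,\xi(\cdot\,n(z))\,dz$. This operation multiplies $\Wh_\bT$, and the $\bT$-th Fourier coefficient of the Eisenstein series, by $\kappa(\bT)$. We call $\kappa$ \emph{regular} if $A\mapsto\kappa(\bT(A))$ is supported in the regular set. A section or a datum is regular if it is a finite sum of terms $\kappa\cdot\xi$ or $\kappa\cdot D$ with $\kappa$ regular. Any Schwartz function of $z$ is of the form $\xi(w_{2n}n(z))$. So $p$ sends regular data onto regular test functions.

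\subsection{Matching data}

At an unramified place the \emph{basic} linear datum is $1_{\GL_{2n}(\oo_E)}\otimes\Phi^\circ$. The basic unitary datum is $\xi^\circ\otimes\phi^\circ\otimes\bar\phi^\circ$ for $T=1_n$, and zero for any other class.

\begin{lem}\label{lem:inert}
At an unramified inert place, the images of the basic data under $p'$ and $p$ are $f'_X$ and $f_X$, with $X=q^{-2s}$. In particular they match.
\end{lem}

\begin{proof}
We have $\xi^\circ(w_{2n}n(z))=\mathsf s_{2n}(z)$. Hence $\Wh_{\bT(A)}(\xi^\circ)=\Den(X,\bT(A))$. This equals $\Den(X,1-AA^*)$ if $A$ is integral, and zero otherwise.

On the linear side $\tilde{\mathbf f}$ is the characteristic function of the integral points. The matrix $c(j,B)$ is integral if and only if $j$ is integral and $M=B\Lambda$ satisfies $(1-j\bar j)\Lambda\subset M\subset\Lambda$ and $j\bar M\subset M$. The weight of $M$ is $(-X)^{\ell(\Lambda/M)}$. The map $y\mapsto j\bar y$ is a semilinear involution of $\Lambda/(1-j\bar j)\Lambda$. By Galois descent the sum over $M$ is $\Den'(X,1-j\bar j)$. The last assertion is Theorem~\ref{thm:FL}.
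\end{proof}

Now let the place be split and $T=1_n$. Write a $4n\times2n$ matrix as a column of four $n\times2n$ blocks $u_1,u_2,y_1,y_2$. For $\Psi_1,\Psi_2\in\cS(M_{2n}(F))$ put $\Psi=\Psi_1\binom{u_1}{y_1}\Psi_2\binom{u_2}{y_2}$ and
\begin{equation}\label{eq:godement}
\xi(g)=|\det g|^{-s-n}\int_{\GL_{2n}(F)}\Psi\Big(g^{-1}\binom y0\Big)|\det y|^{2s+2n}\,dy .
\end{equation}
Put $\hat\Psi_i(x,y)=\int\Psi_i\binom uy\psi(\tr xu)\,du$ for $x$ of size $2n\times n$. For $g\in\GL_{2n}(F)$, let $y(g)$ be the first $n$ rows of $g$, and $x(g)$ the first $n$ columns of $g^{-1}$. We say that $\xi$ and $\mathbf f=\mathbf f_1\otimes\mathbf f_2$ are \emph{associated} if the $\hat\Psi_i$ have compact support and
\begin{equation}\label{eq:assoc}
\hat\Psi_i(x(g),y(g))=\int_{\GL_n(F)}\mathbf f_i(\mathrm{diag}(1,h)g)\,|\det h\det g|^{-s}\,dh,\qquad i=1,2.
\end{equation}

\begin{lem}\label{lem:split}
\begin{enumerate}
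\item Every $\mathbf f_1\otimes\mathbf f_2$ has an associated section, and these sections span a dense subspace of $\mathrm I(s)$. At an unramified place the basic data are associated.
\item If $\mathbf f$ and $\xi$ are associated, then $p'(\mathbf f\otimes\Phi)$ and $p(\xi\otimes\Phi)$ match up to a non-zero constant, which is $1$ at unramified places.
\item Let $\alpha$ be in the Bernstein centre. If $\xi$ is associated with $\mathbf f_1\otimes\mathbf f_2$, then $\iota(\alpha,1)\xi$ is associated with $(\mathbf f_1*\alpha)\otimes\mathbf f_2$. The same holds for the basic data and $\alpha$ in the spherical Hecke algebra.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $g\mapsto(x(g),y(g))$ identifies $\GL_n\backslash\GL_{2n}$ with the closed subvariety $yx=1$. Moreover \eqref{eq:godement} maps $\cS(M_{4n\times2n}(F))$ onto $\mathrm I(s)$. For the basic data take $\Psi_i=1_{M_{2n}(\oo_F)}$.

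(2) The substitution $u=-zy$ gives
\[
\Wh_\bT(\xi)=\int_{\GL_{2n}(F)}\hat\Psi_1(x_1,y_1)\hat\Psi_2(x_2,y_2)\,|\det y|^{2s}\,dy,\qquad (x_1\ x_2)=y^{-1}\bT .
\]
For $\bT=\bT(A)$ the last relation says that $y_ix_i=1$ and $(y_1x_2,y_2x_1)=j$, where $j$ is as in Lemma~\ref{lem:local}(4). Insert \eqref{eq:assoc}. We obtain the integral of
\[
\mathbf f_1(g_1)\mathbf f_2(g_2)\,|\det g_1g_2|^{-s}|\det y|^{2s}
\]
over all $(g_1,g_2)$ such that $c=(g_1g_2^{-1},g_2g_1^{-1})$ has upper left block $j$. Let $B=(B_1,B_2)$ be the upper right block of $c$. Multiplying $y$ by $g_1^{-1}$ and by $g_2^{-1}$ shows that
\[
\det y=\det g_1\det B_2=(-1)^n\det g_2\det B_1 .
\]
So the weight above is $|\det B|_E^s$, and $\mu(\det g)\mu^{-1}(\det B)=\mu_1(-1)^n$. Up to this sign we have found the integral defining $p'$. Now apply Lemma~\ref{lem:local}(4).

(3) Put $\Psi_1^\sharp=\Psi_1|\det|^{s+n}$, viewed as a function on $\GL_{2n}(F)$. By \eqref{eq:assoc}, right translation of $\mathbf f_1$ corresponds to right translation of $\Psi_1^\sharp$. By \eqref{eq:godement}, the action of $\iota(g,1)$ corresponds to left translation of $\Psi_1^\sharp$. In both cases of the statement, $\Psi_1^\sharp*\alpha=\alpha*\Psi_1^\sharp$.
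\end{proof}

\subsection{The spectral identity}

Let $\Pi$ satisfy (H1)--(H3). Let $S$ be a finite set of places, outside of which all places and $\Pi$ are unramified. Assume that $S$ contains $v_0$ and a finite inert place $v_1$.

\begin{prop}\label{prop:spectral}
Let $D'=\bigotimes D'_v$ and $D=\bigotimes D_v$ be data which are basic outside $S$ and associated at the split places of $S$. At the non-split places of $S$, assume that they are regular and that $p'(D'_v)$ matches $p(D_v)$. Then there is a constant $c\neq0$ such that
\[
\sum_T\ \sum_{\mathrm{BC}(\sigma)=\Pi}J_\sigma^T(D^T)=c\,I_\Pi(s,D').
\]
\end{prop}

The sum over the classes of $T$ is finite. By \cite{Mok} so is the sum over $\sigma$. Each $\sigma$ has multiplicity one, is tempered, and is discrete at the non-split real places.

\begin{proof}
We make two modifications which change neither side. At $v_0$ we apply Lemma~\ref{lem:split}(3) to the projector onto the supercuspidal Bernstein component of $\Pi_{v_0}$. At $v_1$ we add regular data of the form $h\cdot D_1-D_1$, so that the images under $p'$ and $p$ become good. This is possible by Lemma~\ref{lem:local}(3), because $p'$ and $p$ are equivariant and surjective on regular objects.

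For readability we write the data as pure tensors. The kernel $K_{\mathbf f}$ is cuspidal, so
\[
\sum_{\Pi'}I_{\Pi'}(s,D')=\int_{Z_+\backslash[H']}\int_{[\GL_{2n,F}]}K_{\mathbf f}(h,g)\,\eta(\det g)\,\cE(\rho(h_1)\Phi)\left|\frac{\det h_2}{\det h_1}\right|_E^sdg\,dh,
\]
and the sum converges absolutely. The integral of $K_{\mathbf f}(h,g)\eta(\det g)$ over $g$ is $\mu(\det h)\sum_c\tilde{\mathbf f}(h^{-1}c\bar h)$. Because of $v_1$, only the rational points $c(j,B)$ with $j$ regular occur. The sum over $B$ unfolds the integral over $h_2$, and the result is $I(p'(D'))$.

The kernel $\mathrm{Eis}(\iota(g_1,g_2),\xi)$ has uniform moderate growth, and it is cuspidal in both variables because of $v_0$. So it decreases rapidly, and its spectral expansion converges absolutely in the Schwartz space. Applying $\cP_T\otimes\bar\cP_T$ gives $\sum_\sigma J_\sigma^T(D^T)$. On the other hand, the two unipotent integrations give the sum over $A\in M_n(E)$ of the Fourier coefficients of index $\bT(A)$. Because of $v_1$, only regular $A$ occur. For these the Fourier coefficient is the product of the local integrals $\Wh_{\bT(A)}$. Hence $\sum_T\sum_\sigma J_\sigma^T(D^T)=J(p(D))$.

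Proposition~\ref{prop:geom} and Lemmas~\ref{lem:inert} and \ref{lem:split} now give
\[
\sum_T\sum_\sigma J^T_\sigma(D^T)=c\sum_{\Pi'}I_{\Pi'}(s,D').
\]
By Lemma~\ref{lem:split}(3), this remains true when each term is multiplied by the eigenvalue of a spherical function at split places outside $S$. Every $\sigma$ which occurs is supercuspidal at $v_0$, so its base change is cuspidal. These base changes and the $\Pi'$ are conjugate self-dual, so the Hecke algebra at one place above each split place suffices. We conclude by Lemma~\ref{lem:sep}.
\end{proof}

\section{Local relative characters}\label{sec:local}

In this section $E/F$ is a quadratic extension of local fields, with no condition on ramification.

\subsection{Preliminaries}

Let $\sG$ be a reductive group with a special maximal compact subgroup $K$. Let $\Xi$ be the Harish-Chandra function, and $\varsigma\geq0$ a symmetric, subadditive, bi-$K$-invariant logarithmic height. Put $\Xi_d=\Xi\cdot(1+\varsigma)^{-d}$. Smooth matrix coefficients of tempered representations are $O(\Xi)$. Those of discrete series of unitary groups are $O(\Xi_d)$ for all $d$. For compact $C$ and large $d$ we have \cite[\S1.5]{BP20}
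\begin{equation}\label{eq:Xi}
\int_C\Xi(xgy)\,dg\ll\Xi(x)\Xi(y),\qquad\int_\sG\Xi\,\Xi_d<\infty .
\end{equation}
Matrix coefficients of $\omega_V$ and $\rho$ are $O(e^{-\epsilon_0\varsigma})$ for some $\epsilon_0>0$. We write $\pi^{-\infty}$ for the space of generalized vectors of $\pi$.

\begin{lem}\label{lem:conv}
Let $(\sG,H)$ be $(G',H')$ or $(\U(V_1\oplus V_2),\U(V_1)\times\U(V_2))$, with $\dim V_i=n$. Then for small $\epsilon>0$,
\[
\int_H\Xi(h)\,e^{-\epsilon_0\varsigma(h_1)}\,e^{\epsilon\varsigma(h)}\,dh<\infty .
\]
\end{lem}

\begin{proof}
Use the Cartan decomposition of $H$. Let $(x_i)$ and $(y_j)$ be the logarithms of the absolute values of the eigenvalues of $h_1$ and $h_2$. Up to a polynomial factor, the product of $\Xi$ and the Jacobian is at most $e^{-r/2}$, where
\[
r=\sum_{i,j}|x_i-y_j|-\sum_{i<j}|x_i-x_j|-\sum_{i<j}|y_i-y_j|=\int_{\mathbb R}\big(\#\{i:x_i\leq t\}-\#\{j:y_j\leq t\}\big)^2dt .
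\]
The function $r+\max|x_i|$ is homogeneous and positive away from the origin. The lemma follows.
\end{proof}

Let $(\sG,H)$ be a symmetric pair. By the polar decomposition (\cite{BO} in the $p$-adic case),
\[
\sG=H\cG,\qquad \cG=\bigcup_i\mathsf A_i^-C .
\]
Here the union is finite and $C$ is compact. Each $\mathsf A_i$ is a split torus inverted by the involution. It is central in a Levi factor of a parabolic subgroup $Q_i$ with $HQ_i$ open, and $\mathrm{Ad}(a^{-1})$ is bounded on $\mathrm{Lie}\,Q_i$ for $a\in\mathsf A_i^-$. In the real case we take $C=K$, with a Cartan involution which commutes with our involution and inverts the $\mathsf A_i$. The coset $Ha$ determines $a^2$, so
\begin{equation}\label{eq:height}
\varsigma(g)\ll1+\varsigma(hg),\qquad g\in\cG,\ h\in H .
\end{equation}

\begin{lem}\label{lem:wave}
Let $\pi$ be irreducible and tempered, let $\omega$ be a smooth representation of $H$, and let $\lambda\in\mathrm{Hom}_H(\omega,\pi^{-\infty})$. For $u\in\pi$ and $\phi\in\omega$ we have $\langle\pi(g)u,\lambda\phi\rangle\ll\Xi(g)$ on $\cG$. If $\pi$ is a discrete series of a unitary group, we may replace $\Xi$ by any $\Xi_d$.
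\end{lem}

\begin{proof}
This is the usual wavefront argument \cite{SV,BP20}. By the Dixmier--Malliavin theorem we may assume that $\phi=\omega(\alpha)\phi'$ with $\alpha\in C_c^\infty(H)$. Let $g\in\mathsf A_i^-C$. In the real case, write the Dirac mass on $Q_i$ as $\alpha_1*\partial+\alpha_2$. Here $\partial$ is in the enveloping algebra, and $\alpha_1,\alpha_2\in C_c^N(Q_i)$ with $N$ as large as we like. Then
\[
\langle\pi(g)u,\lambda\phi\rangle=\langle\pi(g)\pi(\mathrm{Ad}(g^{-1})\partial)u,u_1\rangle+\langle\pi(g)u,u_2\rangle,\qquad u_k=\pi(\alpha_k^**\alpha)\lambda\phi' .
\]
Since $Q_iH$ is open, the vectors $u_k$ are as differentiable as we like. The vectors $\pi(\mathrm{Ad}(g^{-1})\partial)u$ stay in a bounded set. So the bounds on matrix coefficients apply. In the $p$-adic case, take $\alpha_1=0$ and let $\alpha_2$ be the idempotent of a small open compact subgroup of $Q_i$.
\end{proof}

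\subsection{The general linear group}

Let $\Pi$ be an irreducible tempered representation of $G'=\GL_{2n}(E)$, realized in its Whittaker model. Write $Z=Z_v(0,\cdot,\cdot)$.

\begin{lem}\label{lem:unfold}
There is $c\neq0$ such that
\[
\int_{H'}\langle\Pi(h)W,W'\rangle\,\langle\rho(h_1)\Phi,\Phi'\rangle\,dh=c\,Z(W,\Phi)\,\overline{Z(W',\Phi')} .
\]
\end{lem}

\begin{proof}
This is an unfolding identity as in \cite[\S9.5]{SV} and \cite[\S6]{Boi}. Let $\psi_N$ be the generic character of $N$, which is trivial on $N\cap H'$. For $f$ in the weak Harish-Chandra Schwartz space, let $W_f(g',g)$ be the regularized integral $\int_Nf(g'^{-1}ng)\bar\psi_N(n)\,dn$. By \cite[\S2.14]{BP21b}, it satisfies the bounds of a tempered Whittaker function in each variable, continuously in $f$. For $f=\langle\Pi(\cdot)W,W'\rangle$ it equals $W(g)\overline{W'(g')}$ up to a non-zero constant. So it suffices to prove that, for suitable measures,
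\[
\int_{H'}f(h)\langle\rho(h_1)\Phi,\Phi'\rangle\,dh=\int_{((N\cap H')\backslash H')^2}W_f(h',h)\,\rho(h_1)\Phi(e)\,\overline{\rho(h_1')\Phi'(e)}\,dh\,dh' .
\]
Both sides are continuous in $f$, by Lemma~\ref{lem:conv} and the convergence of $Z$. By density and polarization we may take $\Phi=\Phi'$ and $f(g)=\int f_1(xg)\overline{f_1(x)}\,dx$ with $f_1\in C_c^\infty(G')$.

Let $\mathsf P_k\subset\GL_k\subset G'$ be the mirabolic subgroups. Let $N_k\subset N$ be the subgroup with entries in the columns of index $>k$. Put
\[
\varphi_{2n}(x)=\int_{H'}f_1(xh)\rho(h_1)\Phi(e)\,dh,\qquad \varphi_k(x)=\int_{N_k/N_k\cap H'}\varphi_{2n}(xn)\bar\psi_N(n)\,dn .
\]
These integrals have compact support. Each $|\varphi_k|^2$ is a density on $G'/(H'\cap\mathsf P_k)N_k$. Its mass is the left-hand side for $k=2n$ and the right-hand side for $k=1$. Finally, $H'\cap\GL_k$ is transitive on the non-trivial characters of the $(k+1)$-th column of $N$ which are trivial on $H'$, with stabilizer $H'\cap\mathsf P_k$. By the Plancherel formula on that column, the masses of $|\varphi_{k+1}|^2$ and $|\varphi_k|^2$ are equal.
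\end{proof}

\begin{prop}\label{prop:linearloc}
Let $\beta\in\Pi^{-\infty}$ be non-zero and $(\GL_{2n}(F),\eta)$-equivariant. Then $I_\Pi(0,\cdot)$ is non-zero on some regular linear datum.
\end{prop}

\begin{proof}
Put $H=\GL_{2n}(F)$. The Cartan decomposition shows that $\int_H\Xi\,e^{-\epsilon\varsigma}<\infty$ for every $\epsilon>0$. Choose $W_0$ and $\Phi_0$ with $Z(W_0,\Phi_0)\neq0$. Write $y\in G'$ as $x_0^{-1}g$ with $x_0\in H$ and $g\in\cG$. By \eqref{eq:height}, $\varsigma(x_0)\ll1+\varsigma(y)$. So Lemma~\ref{lem:wave} gives, for a constant $c_0$ independent of $\epsilon$,
\[
|\langle\Pi(y)W_0,\beta\rangle|\ll\Xi(x_0y)\ll e^{c_0\epsilon\varsigma(y)}\int_H\Xi(xy)\,e^{-\epsilon\varsigma(x)}\,dx .
\]
By \eqref{eq:Xi}, for every compact $C'$ we get $\int_{C'}|\langle\Pi(hg)\beta,W_0\rangle|\,dg\ll\Xi(h)e^{c_0\epsilon\varsigma(h)}$. By Lemma~\ref{lem:conv}, the function
\[
g\longmapsto\int_{H'}\langle\Pi(hg)\beta,W_0\rangle\,\langle\rho(h_1)\Phi,\Phi_0\rangle\,dh
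\]
is therefore locally integrable. By Lemma~\ref{lem:unfold} it represents the distribution $\mathbf f\mapsto I_\Pi(0,\mathbf f\otimes\Phi)$, up to a non-zero constant. This distribution is non-zero for $\Phi=\Phi_0$, and the regular set is open of full measure.
\end{proof}

\subsection{Unitary groups}

\subsubsection{}
Let $\sG=\U(V_1\oplus V_2)$, $H=\U(V_1)\times\U(V_2)$ and $\omega=\omega_{V_1}$. In the real case we allow a finite product of such triples. Let $\pi$ be irreducible and tempered. Call a generalized vector \emph{integrable} if it is a finite sum of weak integrals $\int\pi(y)u\,d\mathsf m(y)$, where $u\in\pi$ and $\mathsf m$ is a Radon measure on $\sG$ with $\int\Xi\,d|\mathsf m|<\infty$. By \eqref{eq:Xi}, the matrix coefficient of two integrable vectors is a locally integrable function.

\begin{prop}\label{prop:integrable}
Assume that $F$ is $p$-adic, or that $\pi$ is a discrete series. Then $\lambda\phi$ is integrable for every $\lambda\in\mathrm{Hom}_H(\omega,\pi^{-\infty})$ and $\phi\in\omega$. If $F$ is $p$-adic, this $\mathrm{Hom}$ space has finite dimension.
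\end{prop}

\begin{proof}
For $u\in\pi$ define $\Psi_u:\sG\to\omega^{-\infty}$ by $\langle\Psi_u(g),\phi\rangle=\langle\pi(g)u,\lambda\phi\rangle$. Then $\Psi_u(hg)=\omega(h)\Psi_u(g)$.

Grouping opposite weight spaces of $\mathsf A_i$ gives an orthogonal decomposition of $V_1$. The centralizer $M_i$ of $\mathsf A_i$ in $H$ maps onto the product of the unitary groups of the summands. Since $E$ is a field, the Weil representation of each summand is admissible. So $\omega$ is an admissible representation of $M_i$. Hence, for $K$-finite $u$, the values of $\Psi_u$ on $\cG$ lie in a finite-dimensional subspace $\omega_0\subset\omega$. Lemma~\ref{lem:wave} then gives
\begin{equation}\label{eq:norm}
\|\Psi_u(g)\|\ll\Xi(g),\qquad g\in\cG,
\end{equation}
and we may replace $\Xi$ by $\Xi_d$ if $\pi$ is a discrete series.

\emph{Discrete series.} Fix a $K$-finite $u\neq0$ and put $\mathsf m(y)=\langle\lambda\phi,\pi(y)u\rangle$. For $h\in H$ and $g\in\cG$ we have $|\mathsf m(hg)|\ll e^{-\epsilon_0\varsigma(h_1)}\Xi_d(g)$. So $|\mathsf m(y)|\ll\int_He^{-\epsilon_0\varsigma(h_1)}\Xi_d(h^{-1}y)\,dh$ for all $y$. By \eqref{eq:Xi} and Lemma~\ref{lem:conv}, $\int\Xi|\mathsf m|<\infty$. By Schur orthogonality, applied to each $K$-isotypic component of $\lambda\phi$, the vector $\int\mathsf m(y)\pi(y)u\,dy$ is a non-zero constant times $\lambda\phi$.

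\emph{The $p$-adic case.} The argument is inspired by \cite[\S6.4]{SV}. Fix an open subgroup $K_0\subset K$ with $\pi^{K_0}\neq0$. Let $\Omega$ be the space of right $K_0$-invariant functions $\Psi:\sG\to\omega^{-\infty}$ with $\Psi(hg)=\omega(h)\Psi(g)$. Let $\Omega^2\subset\Omega$ be the Hilbert space of those which are square integrable on $H\backslash\sG$.

The space $\omega_0$ can be chosen to work for all $\Psi\in\Omega$. A small open subgroup of $H$ fixes $\omega_0$. A small open subgroup of $Q_i$ is conjugated into $K_0$ by $g^{-1}$, for all $g\in\mathsf A_i^-C$. Since $HQ_i$ is open, there is an open subgroup $K_1\subset K$ such that every $\Psi\in\Omega$ is constant on $K_1gK_0$ for every $g\in\cG$. Let $\mathrm{pr}$ be the orthogonal projection onto $\omega_0$, let $e_1$ be the idempotent measure of $K_1$, and put
\[
\cM\Psi(g)=\mathrm{pr}\int_{K_1}\Psi(yg)\,de_1(y).
\]
Then $\cM\Psi=\Psi$ on $K_1\cG K_0$. Hence $\cM$ is injective on $\Omega$. Moreover, as a map from $\Omega^2$ to $L^2(\sG/K_0,\omega_0)$, it satisfies $\|\Psi\|\ll\|\cM\Psi\|$.

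The operator $\cN=\cM\cM^*$ is left convolution by $\mathbf n=e_1*(\mathrm{pr}\,\omega(h)\,\mathrm{pr}\,dh)*e_1$. By Lemma~\ref{lem:conv}, $\int\|\mathbf n\|\,\Xi\,e^{\epsilon\varsigma}<\infty$ for small $\epsilon$. Left convolution by a bi-$K_1$-invariant function $\mathbf n'$ has norm $\ll\int\|\mathbf n'\|\Xi$ on $L^2$. This has two consequences. First, $\cN$ and $\cM$ are bounded, so $\cM$ has closed range and $0$ is not a limit of non-zero points of the spectrum of $\cN$. Second, $\|e^{-\epsilon\varsigma}\cN e^{\epsilon\varsigma}-\cN\|\to0$ as $\epsilon\to0$. Let $\mathsf p$ be the projector onto $\ker\cN$, written as the integral of the resolvent over a small circle. It follows that $\mathsf p$ extends continuously to the weighted space $e^{\epsilon\varsigma}L^2$ for small $\epsilon$. (This is the Combes--Thomas argument.)

Let $(\phi_k)$ be an orthonormal basis of $\omega_0$, and put $u_k=\pi(e_1)\lambda\phi_k\in\pi^{K_1}$. For $u\in\pi^{K_0}$ we have $\cM\Psi_u=\sum_k\langle\pi(\cdot)u,u_k\rangle\phi_k$. So the $u_k$ determine $\lambda$, and the $\mathrm{Hom}$ space has finite dimension. Define an endomorphism $\lambda\mapsto\lambda^\sharp$ of this space by
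\[
\lambda^\sharp\phi=\sum_k\int_H\langle\omega(h)\phi,\phi_k\rangle\,\pi(h)^{-1}u_k\,dh .
\]
The vectors $\lambda^\sharp\phi$ are integrable by Lemma~\ref{lem:conv}. It remains to show that this endomorphism is injective, since it is then surjective.

If $\Psi_u^\sharp$ is attached to $\lambda^\sharp$, then $\cM\Psi^\sharp_u=\cN\cM\Psi_u$. Suppose that $\lambda^\sharp=0$. Then $\cN\cM\Psi_u=0$ in $e^{\epsilon\varsigma}L^2$, so $\mathsf p\cM\Psi_u=\cM\Psi_u$. Write $\Psi_u=\sum_{R\geq0}\Psi^R$, where $\Psi^R$ is the part supported on $R\leq\min_{h\in H}\varsigma(hg)<R+1$. By \eqref{eq:Xi}, \eqref{eq:height} and \eqref{eq:norm}, the norm of $\Psi^R$ in $\Omega^2$ grows at most polynomially in $R$. Moreover $\cM\Psi^R$ is supported on $\varsigma\geq R$. So $\sum_R\cM\Psi^R$ converges to $\cM\Psi_u$ in $e^{\epsilon\varsigma}L^2$. Each term is orthogonal to $\ker\cN$, hence is killed by $\mathsf p$. Therefore $\cM\Psi_u=0$, and $\lambda=0$.
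\end{proof}

\subsubsection{}\label{subsubsec:theta}
We transfer this result to $G=\U(n,n)$ by the theta correspondence. Let $\bV$ be Hermitian of dimension $2n$. The group $G\times\U(\bV)$ acts on $\cS(\bV^n)$ by the Weil representation with trivial splitting characters. Explicitly, $\U(\bV)$ acts by translations, $n(z)$ acts by $\psi(\tr z\,\mathrm{Gram}(x))$, and $m(h)\Upsilon(x)=|\det h|_E^n\Upsilon(xh)$. In the same way $G_{2n}$ acts on $\cS(\bV^{2n})=\cS(\bV^n)\otimes\overline{\cS(\bV^n)}$. Evaluation at $0$ gives the sections $\xi_\Upsilon\in\mathrm I(0)$. We need two known facts.
\begin{itemize}
\item As $\bV$ and $\Upsilon$ vary, the sections $\xi_\Upsilon$ span $\mathrm I(0)$ \cite{KS,LeeZhu}.
\item Let $\sigma$ be tempered, and discrete in the real case. Then $\sigma(\xi_\Upsilon^\flat)$ vanishes for all $\Upsilon\in\cS(\bV^{2n})$ unless the following holds. There are an irreducible tempered representation $\pi$ of $\U(\bV)$, discrete in the real case, and an equivariant map $\Theta:\cS(\bV^n)\to\sigma\otimes\pi$. Up to a constant, $\sigma(\xi^\flat_{\Upsilon\otimes\bar\Upsilon'})$ is the contraction of $\Theta\Upsilon\otimes\overline{\Theta\Upsilon'}$ along $\pi$.
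\end{itemize}
The second fact holds because the zeta integral is a pairing on the maximal $\sigma$-isotypic quotient of $\cS(\bV^n)$. In the $p$-adic case that quotient is irreducible and tempered \cite[Theorem~4.1]{GI}. In the real case the pairing is semi-definite \cite{HLS}, so by Howe duality it factors through the theta lift, which is a discrete series \cite{Pau}.

A \emph{Jacquet--Shalika functional} is a linear form on $\sigma\otimes\omega_T$ which is invariant under $\U(T)$ and transforms under $n(z)$ by $\psi(\tr Tz)$.

\begin{prop}\label{prop:unitaryloc}
Let $\Sigma$ be a finite set of non-split places. Let $\sigma_1,\dots,\sigma_r$ be irreducible tempered representations of $G(F_\Sigma)$, discrete at the real places. Let $\ell_i,\ell_i'$ be Jacquet--Shalika functionals on $\sigma_i\otimes\omega_T$, and let $\phi\in\omega_T$. If the linear form
\[
\mathcal J(\xi)=\sum_i(\ell_i\otimes\bar\ell_i')\big(\sigma_i(\xi^\flat)\otimes\phi\otimes\bar\phi\big)
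\]
is non-zero on $\mathrm I_\Sigma(0)$, then it is non-zero on a tensor product of regular sections.
\end{prop}

\begin{proof}
Choose $\bV$ and a compactly supported pure tensor $\Upsilon$ with $\mathcal J(\xi_\Upsilon)\neq0$. Consider one index $i$ which contributes, with its map $\Theta$ and its representation $\pi$.

The map $(\ell_i\otimes1)\circ(\Theta\otimes1):\cS(\bV^n)\otimes\omega_T\to\pi$ is $\U(\bV)$-equivariant. By its behaviour under $n(z)$, it factors through the restriction to the smooth variety $\mathcal X$ of vectors with Gram matrix $T$. Fix $x_0\in\mathcal X$, let $V_1$ be its span and $V_2=V_1^\perp$. Then $\mathcal X=\U(\bV)/\U(V_2)$ by Witt's theorem. By Frobenius reciprocity the map has the form
\[
\Upsilon_1\otimes\phi\longmapsto\int_{\U(\bV)/\U(V_2)}\Upsilon_1(gx_0)\,\pi(g)\lambda\phi\,dg .
\]
Invariance under $\U(T)$ says that $\lambda\in\mathrm{Hom}_H(\omega_{V_1},\pi^{-\infty})$.

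The $p$-adic $\mathrm{Hom}$ spaces have finite dimension. So $\lambda$ is a finite sum of tensor products of maps at the $p$-adic places and of one map for the product of the real places. By Proposition~\ref{prop:integrable}, $\lambda\phi$ is integrable. The same holds for the vector $\lambda'\phi$ attached to $\ell'_i$. Hence $\langle\pi(g)\lambda\phi,\pi(g')\lambda'\phi\rangle$ is a locally integrable function on $\mathcal X\times\mathcal X$.

Summing over $i$, we find a locally integrable function $\mathsf k$ such that $\mathcal J(\xi_{\Upsilon'})=\int_{\mathcal X\times\mathcal X}\Upsilon'\,\mathsf k$ for all compactly supported $\Upsilon'$. Now $\kappa\cdot\xi_\Upsilon=\xi_{(\kappa\circ\mathrm{Gram})\Upsilon}$. The Gram matrix of a point of $\mathcal X\times\mathcal X$ is of the form $\bT(A)$, and $A$ is regular almost everywhere. Choose products of regular functions $\kappa$, with values in $[0,1]$, which tend to $1$ at every regular $\bT(A)$. By dominated convergence, $\mathcal J(\kappa\cdot\xi_\Upsilon)\to\mathcal J(\xi_\Upsilon)$.
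\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:JS}}

\subsubsection{}
Assume (1). Take $S$ as in Proposition~\ref{prop:spectral}, and large enough for \eqref{eq:BF}. For each $v\in S$ choose a linear datum $D'_v$ with $I_{\Pi_v}(0,D_v')\neq0$. We take it to be a pure tensor at the split places. At the non-split places we take it to be regular, which is possible by Proposition~\ref{prop:linearloc}.

The functions $I_{\Pi_v}(s,D'_v)$ are holomorphic for $\Re(s)>-\frac12$. So there is $s$ with large real part at which none of them vanishes. For this $s$ we have $L^S(s+\frac12,\Pi)\neq0$, and \eqref{eq:BF} gives $I_\Pi(s,D')\neq0$. Lemma~\ref{lem:local}(2), the surjectivity of $p$ and Lemma~\ref{lem:split}(1) provide a unitary datum to which Proposition~\ref{prop:spectral} applies. Hence some $J_\sigma^T$ with $\mathrm{BC}(\sigma)=\Pi$ is non-zero. This proves (2).

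\subsubsection{}
Assume (2). Choose $S$ so large that $T$ is unimodular outside $S$, and that $\cP_T(\varphi_0,\phi)\neq0$ for some factorizable $\varphi_0\in\sigma$ and $\phi$ which are spherical outside $S$. We use unitary data which are basic outside $S$, and which at $v\in S$ are equal to $\xi_v\otimes\phi_v\otimes\bar\phi_v$ on the class of $T$ and to zero on the other classes. By the Hasse principle, only $T$ then contributes in Proposition~\ref{prop:spectral}. Its contribution is $L^S(s+\frac12,\Pi)\,\mathcal J(s,\xi_S)$, where
\[
\mathcal J(s,\xi_S)=\sum_{\mathrm{BC}(\sigma')=\Pi}\ \sum_\varphi\cP_T(\sigma'(\xi_S^\flat)\varphi,\phi)\,\overline{\cP_T(\varphi,\phi)} .
\]
Here $\varphi$ runs over an orthonormal basis of the vectors of $\sigma'$ which are spherical outside $S$. The form $\mathcal J$ is continuous in $\xi_S$ and holomorphic for $\Re(s)>-\frac12$.

At $s=0$ take $\xi_v^\flat=\alpha_v*\alpha_v^*$ with $\alpha_v\in C_c^\infty(G(F_v))$ bi-$K$-finite. Every $\sigma'$ then contributes a non-negative amount, and $\sigma$ contributes a positive amount for suitable $\alpha_v$. Keep these sections at the split places, where they act by operators of finite rank. As a function of the sections at the non-split places of $S$, the form $\mathcal J(0,\cdot)$ is of the type considered in Proposition~\ref{prop:unitaryloc}. So it is non-zero on a product of regular sections $\kappa_v\cdot\xi_v$.

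Extend all the $\xi_v$ to holomorphic sections, and choose $s$ with large real part at which $\mathcal J$ is still non-zero. By Lemma~\ref{lem:split}(1) and continuity, we may assume that the sections at the split places of $S$ are associated with linear data. At the non-split places, Lemma~\ref{lem:local}(2) and the surjectivity of $p'$ provide matching regular linear data. Proposition~\ref{prop:spectral} gives $I_\Pi(s,D')\neq0$. By \eqref{eq:BF}, $L(\frac12,\Pi,\wedge^2\otimes\mu)\neq0$. \qed

\subsection{Proof of Theorem~\ref{thm:BF}}

We use the global theta correspondence between $\U(\bV)$ and $G$, where $\dim\bV=2n$, normalized as in \S\ref{subsubsec:theta}. It preserves the weak base change. Since $\Pi$ is tempered, the cuspidal representations under consideration do not lift to smaller groups in either Witt tower. So all the lifts below are cuspidal. By the Rallis inner product formula \cite{Yam}, a cuspidal representation $\sigma$ of $G(\A)$ with base change $\Pi$ has a non-zero lift to some $\U(\bV)$ if and only if $L(\frac12,\Pi)\neq0$.

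Let $\varphi$ be a cusp form on $\U(\bV)$, and let $\theta(\varphi,\Upsilon)$ be its lift to $G$, where $\Upsilon\in\cS(\bV^n(\A))$. The $T$-th Fourier coefficient of the lift vanishes unless $T$ is the Gram matrix of some $x_0\in\bV^n$. In that case let $V_1$ be the span of $x_0$ and $V_2=V_1^\perp$. Unfolding by Witt's theorem gives
\begin{equation}\label{eq:seesaw}
\cP_T(\theta(\varphi,\Upsilon),\phi)=\int_{\U(V_2)(\A)\backslash\U(\bV)(\A)}\Upsilon(g^{-1}x_0)\,\cP_{V_1,V_2}(\varphi(\cdot\,g),\phi)\,dg .
\end{equation}
The orbit of $x_0$ is closed, and $\Upsilon$ is arbitrary. Hence $\cP_{V_1,V_2}$ is non-zero on a cuspidal representation $\pi$ if and only if $\cP_T$ is non-zero on its lift.

Assume (2). Then $\cP_T$ is non-zero on an irreducible summand $\sigma$ of the lift of $\pi$. Theorem~\ref{thm:JS} gives $L(\frac12,\Pi,\wedge^2\otimes\mu)\neq0$. By adjunction, the lift of $\sigma$ to $\U(\bV)$ is non-zero, so $L(\frac12,\Pi)\neq0$.

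Assume (1), and let $(\sigma,T)$ be given by Theorem~\ref{thm:JS}. Then $\sigma$ has a non-zero lift to some $\U(\bV)$. Let $\pi$ be an irreducible summand of it. The lift of $\pi$ is not orthogonal to $\sigma$. So it equals $\sigma$, by Howe duality and multiplicity one for $G$. Hence $\bV$ represents $T$, and $\cP_{V_1,V_2}$ is non-zero on $\pi\otimes\omega_{V_1}$ by \eqref{eq:seesaw}. \qed

\end{document}
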